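# A sharp threshold for the unateness of k-SAT functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Balogh, Dong, Lidický, Mani and Zhao proved that, for fixed $k$, almost all $k$-SAT functions of $n$ variables are unate. We determine exactly how fast $k$ may grow for this to remain true. The threshold is at $k\approx 0.2271n$, and the transition window has bounded width. We also prove the Bollobás–Brightwell conjecture that there are $2^{(1+o(1))\binom nk}$ $k$-SAT functions whenever $2\le k\le(1/2-\varepsilon)n$.

## 1. Introduction

A *clause* is a conjunction of $k$ literals on distinct variables, and a *$k$-SAT function* is a disjunction of clauses. It is *unate* if it has such a formula in which no variable occurs with both signs. Let $\mathrm{SAT}(k;n)$ be the number of $k$-SAT functions of $n$ variables. Logarithms are binary, and
$$N=\binom nk,\qquad \Lambda=\binom n{k-1}\frac{n-k+2}{2^{\,n-k+1}}.$$
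There are at most $2^{N+n}$ unate functions. Unate formulae that use every variable define distinct functions, so for $2\le k\le n/3$ there are $(1+o(1))2^{N+n}$ of them.

**Previous results.** Bollobás, Brightwell and Leader [5] conjectured that $\mathrm{SAT}(k;n)=(1+o(1))2^{N+n}$ for fixed $k\ge2$. This was proved by Allen [1] for $k=2$, by Ilinca and Kahn [10] for $k=3$, and by Balogh, Dong, Lidický, Mani and Zhao [2] for every fixed $k$.

For growing $k<n/2$, the upper bound in [5] loses at least a constant factor in the exponent. Bollobás and Brightwell [4] conjectured that $\log\mathrm{SAT}(k;n)\sim N$ for $k\le(1/2-\varepsilon)n$. The authors of [2] record this as open and ask for the threshold in $k$ below which a typical function is unate. They note that their method seems hard to push beyond $k\approx\log n$.

**New results.** We settle both problems. All limits are as $n\to\infty$.

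**Theorem 1.** *Uniformly for $2\le k\le n/3$,*
$$\mathrm{SAT}(k;n)=2^{N+n}\exp\big((1+o(1))\Lambda+o(1)\big).$$

**Theorem 2.** *Uniformly for $2\le k\le n$, the proportion of $k$-SAT functions that are unate is $e^{-\Lambda}+o(1)$.*

Let $h$ be the binary entropy function, let $\alpha\approx0.2271$ be the root of $h(\alpha)=1-\alpha$ in $(0,1/2)$, and put
$$k^*=\alpha n-\frac{\log n}{2\log(2(1-\alpha)/\alpha)}.$$
By Stirling's formula, the proportion in Theorem 2 tends to $1$ if and only if $k-k^*\to-\infty$. It tends to $0$ if and only if $k-k^*\to+\infty$.

**Theorem 3.** *For every $\varepsilon>0$ there is $c>0$ such that, uniformly for $2\le k\le(1/2-\varepsilon)n$,*
$$\log\mathrm{SAT}(k;n)=(1+O(e^{-cn}))N+n+o(1).$$
*In particular, the Bollobás–Brightwell conjecture holds.*

**Method.** The proofs in [2, 10] count *minimal* formulae, in which each clause has a private point satisfying no other clause. This cannot work for linear $k$. Choosing one clause $\bar x_y\wedge\bigwedge_{i\in P}x_i$ for each $(k-1)$-set $P$ already gives $2^{\Omega(N\log n)}$ minimal formulae.

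Instead, Sections 3–5 count functions directly for linear $k$, as maximal independent sets of a bipartite graph. The random chain in Section 3 is a probabilistic form of Meshulam's packing bound for subcubes [13], as reproved by Ellis [7]. We prove a stability version of that bound. We combine it with entropy, the container algorithm of Kleitman and Winston [11], and a decomposition into connected defects in the style of Sapozhenko (see [14]). Section 6 passes to smaller $k/n$ by induction on $n$. The theorem of [2] is used only for $k$ below an absolute constant.

## 2. Preliminaries

We identify points of $\{0,1\}^n$ with subsets of $[n]$. The *Johnson graph* joins a $k$-set $K$ to each $K-a+b$ with $a\in K$, $b\notin K$. Distances between $k$-sets refer to this graph. We use three standard facts.

* **Shearer's inequality** [6]. If a random index set $T$ contains each index with probability at least $p$, then $\mathbb E_T H(X_T)\ge pH(X)$ for every finite random vector $X$.
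* **Bollobás's inequality** [3]. If finite sets satisfy $A_i\cap B_j=\emptyset\iff i=j$, then $\sum_i\binom{|A_i|+|B_i|}{|A_i|}^{-1}\le1$.
* **Isoperimetry** (Lee and Yau [12]; see also the introduction of [8]). If $\varepsilon n\le k\le n/2$, every nonempty family $\mathcal A$ of $k$-sets satisfies
$$\sum_{K\in\mathcal A}\mathbb P_{a,b}(K-a+b\notin\mathcal A)\ge \frac{c_\varepsilon}{n}|\mathcal A|\log\frac N{|\mathcal A|}.\tag{1}$$

For partial assignments, write $\rho\preceq\sigma$ if $\sigma$ extends $\rho$. Clauses are the partial assignments of size $k$, and points are those of size $n$. Let $G$ be the bipartite graph joining a clause $C$ to a point $z$ when $C\preceq z$.

An *implicant* of $f$ is a clause that implies $f$. Let $I(f)$ consist of the implicants and the zeros of $f$. Then $f\mapsto I(f)$ is a bijection from $k$-SAT functions to maximal independent sets of $G$. For a vertex set $V$, let $\operatorname{mis}(V)$ be the number of maximal independent sets of $G[V]$.

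Each edge $(C,z)$ can be written uniquely as $e(u,K)$, where $K$ is the domain of $C$ and $u=z\triangle K$ is the *centre* of the edge. For $e=e(u,K)$, $a\in K$ and $b\notin K$, put $e^{ab}=e(u,K-a+b)$. For a set $F$ of edges, put
$$\partial F=\sum_{e\in F}\mathbb P_{a,b}(e^{ab}\notin F).$$
The *standard* edge $e(0,K)$ joins the monotone clause on $K$ to the point $K$. An edge is *free* for an independent set $I$ if $I$ contains no neighbour of either endpoint, other than the endpoints themselves.

A set of at most $y$ clauses, or of at most $y$ edges, can be chosen in at most $4^{ny}$ ways.

## 3. Random chains and stability

In Sections 3–5 we fix $0<\varepsilon\le1/6$ and assume that $\varepsilon n\le k\le(1/2-\varepsilon)n$, with $n$ large. The constants $c>0$ and all implied constants depend only on $\varepsilon$.

Let $\mathcal D$ be a family of $M$ $k$-sets. Let $G_{\mathcal D}$ be the subgraph of $G$ induced by

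* the clauses all of whose points of weight $k$ lie in $\mathcal D$, and
* the points all of whose $k$-subsets lie in $\mathcal D$ (this includes all points of weight below $k$).

Adding the standard edges with $K\notin\mathcal D$ gives an induced subgraph $G_{\mathcal D}^+$ in which the added edges are isolated. For an induced matching $F$ of $G_{\mathcal D}$, let $F^+$ be $F$ together with the added edges.

Call a nonempty $\mathcal D$ *admissible* if $n\ge3k$ or $M\ge Ne^{-\varepsilon^2n}$. In Sections 3 and 4, $\mathcal D$ is admissible, $R\ge(\log n)^2$ is an integer bounded by a fixed power of $\log n$, and
$$\xi=M2^{-R}.$$

Choose a uniform point $x$ and reveal its coordinates in a uniformly random order. This gives a random *chain* of partial assignments. It contains a given $\rho$ of size $t$ with probability $\mu(\rho)=\mu_t=2^{-t}/\binom nt$.

For an edge $e=(C,z)$, let $[e]=\{\rho:C\preceq\rho\preceq z\}$, and put $\theta=\mathbb P(|x|\ge k)\ge1-e^{-2\varepsilon^2n}$. Then
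$$\mathbb P(\text{chain meets }[e])=\frac1N\sum_{t\le n}\binom{t-1}{k-1}2^{-t}=\frac\theta N,\qquad 
\mu([e])=\frac1N\sum_{t\le n}\binom tk2^{-t}=\frac{2-O(e^{-cn})}N.$$
Let $w$ be the multiple of $\mu$ for which every $[e]$ has weight $1$.

Call $\rho$ *long* if $|\rho|>k+n/2$. Both sums above describe negative binomial distributions concentrated near $2k$. So all but $e^{-cn}$ of the weight of $[e]$ lies on sizes in $[3k/2,\,k+n/2]$. Consequently there is a constant $\gamma<1$ with the following property. If $T$ is the domain of a $w$-random element of $[e]$, and $A$ is disjoint from the domain of $C$, then
$$\mathbb P(A\subseteq T)\le\gamma^{|A|},\qquad\mathbb P(A\cap T=\emptyset)\le\gamma^{|A|}.\tag{2}$$

For a vertex set $V$, let $U(V)$ be the union of $[e]$ over the edges of $G[V]$, and let $\Phi(V)=w(U(V))$. A chain meets $U(V)$ in consecutive terms.

**Lemma 4.** *The probability that $|x|<k$ and $x$ satisfies a clause of $G_{\mathcal D}$ is at most $e^{-cn}M/N$. The chain meets $U(G_{\mathcal D})$ with probability at most $(1+e^{-cn})M/N$.*

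*Proof.* If $M\ge Ne^{-\varepsilon^2n}$, the first claim follows from the bound on $\theta$. Suppose $n\ge3k$. A point of weight $i<k$ satisfying a clause has at least $n-k-i\ge i+1$ supersets of weight $i+1$ satisfying it. So the number of points of weight $i$ covered by clauses of $G_{\mathcal D}$ is nondecreasing for $i\le k$, and it is at most $M$ for $i=k$. The probability is therefore at most $kM2^{-n}\le e^{-cn}M/N$.

Now suppose that $|x|\ge k$ and that the chain contains $\rho$ with $C\preceq\rho\preceq z$ for an edge $(C,z)$ of $G_{\mathcal D}$. Let $K$ consist of the first $k$ ones revealed. If $\rho$ has at least $k$ ones, then $K\subseteq z$. Otherwise the point $K$ extends $\rho$ and satisfies $C$. In both cases $K\in\mathcal D$. Given $|x|\ge k$, the set $K$ is uniform, and the second claim follows. ∎

A chain meets $[e]$ for at most one edge $e$ of an induced matching. Hence induced matchings of $G_{\mathcal D}$ have at most $M+\xi$ edges. We next show that large ones are nearly closed under the moves $e\mapsto e^{ab}$.

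**Lemma 5 (stability).** *If $F$ is an induced matching of $G_{\mathcal D}$ with $|F|\ge M-m$, where $m\ge\xi$, then $\partial F^+=O(m)$.*

*Proof.* Call $\rho$ *satisfied* if it extends a clause of $F^+$. Write $\rho-a$ for $\rho$ with the variable $a$ unassigned. An *entry* is a pair $(\rho,a)$ such that $\rho$ is satisfied and $\rho-a$ is not. It is *proper* if $\rho\in[e]$ for some $e\in F^+$.

The chain uses the entry $(\rho,a)$ with probability $\mu(\rho)/|\rho|$. By Lemma 4, all entries together have probability at most $\theta+e^{-cn}M/N$. The proper ones have probability $\theta|F^+|/N$. So the improper entries have total probability $O(m/N)$.

Take $e=(C,z)\in F^+$, with $C$ having domain $K$, and take $a\in K$, $b\notin K$. Put $J=[n]\setminus(K+b)$ and $p=k/(n-k)$. Form $T$ by adding each element of $J$ to $K+b$ independently with probability $p$. We claim that any particular $T$ of size $t$ has probability
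$$O\big(N\min(\mu_t,\mu_{t-1})\big).\tag{3}$$
Indeed, $\varphi(t)=p^{t-k}(1-p)^{n-t}/(N\mu_t)$ satisfies
$$\frac{\varphi(t+1)}{\varphi(t)}=\frac{2k}{t+1}\cdot\frac{n-t}{n-2k}.$$
So $\varphi$ is largest at $t=2k$, where it is $O(1)$ by Stirling's formula. This gives (3).

Let $\sigma$ be $z|_T$ with coordinate $b$ flipped. Then $\sigma$ is satisfied and $\sigma-a-b$ is not. So either $(\sigma,a)$ or $(\sigma-a,b)$ is an entry. The first cannot be proper, since $C\preceq\sigma\not\preceq z$. Call $(e,a,b,T)$ a *success* if $(\sigma-a,b)$ is a proper entry, and a *failure* otherwise.

Every failure gives an improper entry. Each improper entry arises from $O(n)$ failures: specifying $b$ in the first case, or $a$ and $z_a$ in the second, recovers $z|_T$ and hence $e$. By (3),
$$\sum_{e\in F^+}\mathbb P_{a,b,T}(\text{failure})=O(m).$$

It remains to show that, for fixed $e,a,b$ with $e^{ab}\notin F^+$, success has probability at most $\max(p,1-p)$. Let $y=z\triangle\{a,b\}$. On success, $\sigma-a\in[e']$ for some $e'=(C',z')\in F^+$ other than $e$. Since $C\not\preceq z'$, we have $z'_a\ne z_a$, so $z'$ agrees with $y$ on $T$. Put
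$$A(e')=J\cap\operatorname{dom}C',\qquad B(e')=z'\triangle y.$$
Then $A(e')\subseteq T$ and $B(e')\subseteq J\setminus T$. These sets are not both empty, as otherwise $e'=e^{ab}$.

Suppose distinct edges $e'$ and $e''=(C'',z'')$ arise, for different choices of $T$. Then $C'\preceq y$ and $C'\not\preceq z''$, so $A(e')\cap B(e'')\neq\emptyset$. Thus Bollobás's inequality applies to these pairs. For each pair $(A,B)$,
$$\mathbb P(A\subseteq T,\ B\cap T=\emptyset)=\frac{\mathbb P(\mathrm{Bin}(|A|+|B|,p)=|A|)}{\binom{|A|+|B|}{|A|}}\le\frac{\max(p,1-p)}{\binom{|A|+|B|}{|A|}}.$$
Summing over the pairs completes the proof. ∎

## 4. Counting maximal independent sets

For a maximal independent set $I$ of $G_{\mathcal D}$, define
$$\operatorname{def}(I)=M-\max\{|F|:F\text{ is an induced matching of }G_{\mathcal D}\text{ whose edges are free for }I\}.$$

**Proposition 6.** *There is $\beta=\beta(\varepsilon)$ such that, for every $m\ge\max(n,\xi)$, at most $2^{M-m}$ maximal independent sets of $G_{\mathcal D}$ have $\operatorname{def}(I)>R^\beta m$.*

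In this section $V$ is a set of vertices of $G_{\mathcal D}$, and $\mathcal F$ is a nonempty family of maximal independent sets of $G_{\mathcal D}$. Those contained in $V$ are also maximal in $G[V]$, and every isolated edge of $G[V]$ is free for them.

### 4.1. Two container algorithms

Call $V$ *thin* if it spans at most $M2^{R^2}$ edges. In that case the long elements of $U(V)$ have weight at most $\xi$. Also, every $U'\subseteq U(V)$ satisfies
$$w(U')\le O(R^2)\,N\,\mathbb P(\text{chain meets }U')+\xi.\tag{4}$$
To see this, note that a chain with more than $2R^2$ terms in $U(V)$ stays for $2R^2$ steps in a single $[e]$. This has probability at most $M2^{R^2}2^{-2R^2}/N$.

Given $I\subseteq V$, to *query* a vertex $v$ means the following. If $v\in I$, delete its neighbours from $V$; otherwise delete $v$. This preserves $I\subseteq V$. If each query is chosen by a fixed rule from the current $V$, the final $V$ is determined by the set of vertices that received a positive answer.

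**Lemma 7.** *If $V$ contains every member of $\mathcal F$, then some thin $V'\subseteq V$ contains at least $2^{-\xi/n}|\mathcal F|$ members.*

*Proof.* Suppose the current $V$ spans $E>M2^{R^2}$ edges. Lemma 4 gives $\Phi(V)\le nM$. By Cauchy–Schwarz, some edge $e=(C,z)$ satisfies
$$\sum_{e'}w([e]\cap[e'])\ge E/(nM).$$
If $e'=(C',z')$ contributes to the sum, then $C'\preceq z$ and $C\preceq z'$. By (2) it contributes at most $\gamma^d$, where $d=\max(|\operatorname{dom}C'\setminus\operatorname{dom}C|,\,|z\triangle z'|)$.

Choose $j=O(R)$ with $\gamma^j\le2^{-2R}$. At most $(n+1)^{3j}\le E/(2nM)$ contributing edges have $d\le j$. So at least $qE$ edges meet the neighbourhood of $C$, where $q=\gamma^{-j}/(2nM)$. In particular $q\le1$.

Query $C$, and repeat until $V$ is thin. Each positive answer multiplies the number of edges by at most $1-q$, so there are at most $3n/q$ such answers. The number of outcomes is at most $4^{3n^2/q}\le2^{\xi/n}$. ∎

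Call $V$ *$L$-pruned* if deleting the neighbourhood of any one vertex of $V$ decreases $\Phi$ by at most $L$.

**Lemma 8.** *Let $L>0$, and let $V$ be thin and contain every member of $\mathcal F$. There are $j\ge0$ and an $L$-pruned $V'\subseteq V$ such that $\Phi(V')\le\Phi(V)-Lj$ and $V'$ contains at least $2^{-2R^2j-\xi}|\mathcal F|$ members.*

*Proof.* Query vertices that violate the condition until none remain. The set $Y$ of positive answers consists of non-isolated vertices of the original $V$, so
$$\sum_Y2^{-2R^2|Y|}\le(1+2^{-2R^2})^{2M2^{R^2}}\le2^\xi.$$
Hence some $Y$ occurs for at least $2^{-2R^2|Y|-\xi}|\mathcal F|$ members. Take $j=|Y|$. ∎

### 4.2. The entropy bound

**Lemma 9.** *Every $V$ satisfies $\log\operatorname{mis}(V)\le\Phi(V)$. Suppose moreover that $V$ is thin and $L$-pruned, with $2\le L\le n^{(1-\gamma)/4}$, and that $\log\operatorname{mis}(V)\ge M-\lambda$ for some $\lambda\ge\xi$. Then $\Phi(V)\le M+O(\lambda)$, and $G[V]$ has at least $M-L^{O(1)}\lambda$ isolated edges.*

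*Proof.* Discard isolated vertices. Let $Z$ be the set of remaining points, and write $U=U(V)$ and $\Phi=\Phi(V)$.

Let $I$ be a uniform maximal independent set of $G[V]$. For $\rho\in U$, let $Y_\rho$ be the indicator that no point of $I$ extends $\rho$. Let $Y_T$ be the vector of those $Y_\rho$ for which $\rho$ has domain $T$. A clause $C\in V$ with domain inside $T$ lies in $I$ exactly when $Y_\rho=1$ for all its extensions $\rho\in U$ with domain $T$. The clauses of $I$ determine $I$. Writing $w_t$ for the weight of an assignment of size $t$, Shearer's inequality therefore gives
$$\log\operatorname{mis}(V)=H(I)\le\sum_Tw_{|T|}H(Y_T)\le\Phi.\tag{5}$$

Put $s=\Phi-H(I)$. Call $\rho\in U$ *ambiguous* if it has at least two extensions in $Z$. Its *branching coordinates* are those on which these extensions disagree. Let $\eta$ be the weight of the ambiguous elements.

*Step 1: degrees of clauses.* For a vertex $v$, let $\omega(v)$ be the weight of the elements of $U$ comparable with $v$. Deleting the neighbourhood of $v$ removes all of them, so $\omega(v)\le L$.

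For a clause $C$, the number $\omega(C)$ is the expected size of the projection of its neighbourhood onto the random set $T$ of (2). Shearer's and Jensen's inequalities give $\omega(C)\ge\deg(C)^{1-\gamma}$. So every clause, and hence every $\rho\in U$, has at most $\Delta=L^{1/(1-\gamma)}$ extensions in $Z$.

*Step 2: $\eta=O(L\Delta s)$.* Join $\sigma,\sigma'\in U$ if they are the two extensions of some $\rho\in U$ at a branching coordinate. We claim that this graph has maximum degree $O(L\Delta)$.

Fix $\sigma\preceq z\in Z$, and let $B$ be the set of coordinates of the edges at $\sigma$. For $b\in B$, choose a clause $C_b\preceq\sigma-b$ in $V$, and a point $z_b\in Z$ extending $\sigma$ with $b$ flipped. If $C_b$ omits $b'\in B$, then $C_b\preceq z_{b'}$. So each $C_b$ omits at most $\Delta$ elements of $B$, including $b$ itself. Hence there is $B'\subseteq B$ with $|B'|\ge|B|/(2\Delta)$ such that $C_b$ uses all of $B'-b$ for each $b\in B'$.

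For $b\in B'$, the elements of $[(C_b,z)]$ that omit $b$ have weight at least $1-\gamma$, and these sets are disjoint for different $b$. Thus $(1-\gamma)|B'|\le\omega(z)\le L$, which proves the claim.

For each ambiguous $\rho$, choose one such pair $\sigma,\sigma'$. The pair determines $\rho$, and we have $w(\sigma)\ge c\,w(\rho)$ and $Y_\rho=Y_\sigma Y_{\sigma'}$. There are two cases.

* If $\mathbb P(Y_\rho=1)\le0.4$, then $H(Y_\rho)\le1-c$. By (5), such $\rho$ have total weight $O(s)$.
* Otherwise $H(Y_\sigma,Y_{\sigma'})\le2-c$. These pairs split into $O(L\Delta)$ matchings, and by (5) each matching has weight $O(s)$.

*Step 3: $s=O(\lambda)$.* Let $\delta(\rho)$ be the fraction of the unassigned coordinates of $\rho$ that are branching. From a non-long $\rho\in U$, the chain leaves $U$ for good at the next step with probability $(1-\delta(\rho))/2$. By Lemma 4,
$$\sum_{\rho\in U\text{ not long}}w(\rho)(1-\delta(\rho))\le M+\xi.$$
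By (2), the elements having two extensions in $Z$ at Hamming distance more than $R^3$ have weight at most $M2^{R^2}\Delta\gamma^{R^3}\le\xi$. Every other non-long $\rho$ has $\delta(\rho)=O(\Delta R^3/n)$. Since $L\Delta^2\le n^{3/4}$, Step 2 gives
$$\Phi\le M+3\xi+O(\Delta R^3\eta/n)\le M+3\xi+s/2.$$
As $\Phi-s\ge M-\lambda$, we obtain $s=O(\lambda)$ and $\Phi\le M+O(\lambda)$.

*Step 4: isolated edges.* Let $Z_2$ be the set of points of degree at least two, and call the other points of $Z$ *leaves*. Every point has $\omega(z)\ge1$, and by (2) those in $Z_2$ have $\omega(z)\ge2-\gamma$. Hence
$$|Z|+(1-\gamma)|Z_2|\le\Phi+\Delta\eta.$$
Also $|Z|\ge H(I)=\Phi-s$. So $|Z_2|$ and $|Z|-H(I)$ are both $O(s+\Delta\eta)$. A leaf that is not in an isolated edge is of one of three kinds.

* It shares its neighbour with another leaf. Leaves with the same neighbour lie in the same maximal independent sets, so there are at most $2(|Z|-H(I))$ of these.
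* More than half of the weight of its interval is ambiguous. There are at most $2\Delta\eta$ of these.
* Neither holds, and it shares its neighbour with some $z\in Z_2$. Deleting the neighbourhood of $z$ removes the unambiguous part of the leaf's interval. These parts are disjoint, so each $z$ accounts for at most $2L$ such leaves.

Thus all but $L^{O(1)}\lambda$ points of $Z$ lie in isolated edges, and $|Z|\ge M-\lambda$. ∎

### 4.3. A cheap initial container

The cost of pruning must be small compared with the deficiency, which may be far smaller than $M$. The next lemma makes this possible.

**Lemma 10.** *Let $m\ge\max(n,\xi)$, and suppose $\operatorname{def}(I)\le m$ for all $I\in\mathcal F$. Then some thin $V$ with $\Phi(V)\le M+O(R^3m)$ contains at least $2^{-mn^{-1/3}}|\mathcal F|$ members.*

*Proof.* Order the $k$-sets at random, and let $\pi(K)$ be the first set at distance exactly $R$ from $K$. Spheres of radius $R$ have more than $2^{4R}$ elements, so any given set lies in the image of $\pi$ with probability $O(2^{-2R})$. Independently, let $\mathcal S$ contain each edge of $G$ with probability $n^{-1/2}$.

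For $I\in\mathcal F$, fix an induced matching $F$ of at least $M-m$ free edges. Put
$$\tilde F=\{e(u,K):e(u,\pi(K))\in F^+\}.$$
For uniform $K$, each step of a random geodesic from $K$ to $\pi(K)$ is a uniform edge of the Johnson graph. So Lemma 5 gives
$$\mathbb E|\tilde F\triangle F^+|\le2R\,\partial F^+=O(Rm).$$

Call the edges of $F^+\cap\tilde F\cap\mathcal S$ *guards*. Obtain $V_0$ from $G_{\mathcal D}$ by deleting, for each guard, all neighbours of its endpoints other than the endpoints themselves. Then $V_0$ contains $I$ and all endpoints of edges of $F$.

For $e=(C,z)\in F$, let $q_e$ be the probability that the chain meets both $[e]$ and $U(V_0)\setminus[e]$. In that event, the term just before or just after its passage through $[e]$ lies in $U(V_0)$. Let $K$ be the domain of $C$.

* The term just before is $z|_{T-a}$ with $a\in K\subseteq T$. Suppose $e^{ab}$ is a guard for some $b\notin T$. The guard's point extends this term, so the only clause of $V_0$ that the term could extend is the guard's. That clause uses $b$, so the term is not in $U(V_0)$.
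* The term just after disagrees with $z$ at one coordinate $b\notin K$. Suppose $e^{ab}$ is a guard for some $a\in K$. The term extends the guard's clause and disagrees with the guard's point at $a$, so it is not in $U(V_0)$.

Let $\delta_e=\mathbb P_{a,b}(e^{ab}\notin F^+\cap\tilde F)$, and condition on the chain meeting $[e]$. Except with probability $e^{-cn}$, each case offers $\Omega(n)$ candidate guards. By symmetry and Markov's inequality, in each case more than half of the candidates lie outside $F^+\cap\tilde F$ with probability at most $2\delta_e$. Therefore
$$\mathbb E_{\mathcal S}\,q_e\le(4\delta_e+e^{-c\sqrt n})/N.$$
Since $\sum_e\delta_e\le\partial F^++|F^+\setminus\tilde F|$, we get $\mathbb E\sum_eq_e=O(Rm/N)$.

By Markov's inequality, we can fix $\pi$ and $\mathcal S$ so that at least half of the members of $\mathcal F$ satisfy all of the following:

1. $O(M2^{-2R})$ edges $e(u,K)\in F$ have $K$ in the image of $\pi$;
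2. $|\tilde F\triangle F^+|=O(Rm)$;
3. $|(\tilde F\setminus F^+)\cap\mathcal S|=O(Rm/\sqrt n)$;
4. $\sum_e q_e=O(Rm/N)$.

The edges in item 1 determine $\tilde F$, so there are at most $2^{m/n}$ choices for it. By item 2, $\tilde F$ has $O(2^Rm)$ edges in $G_{\mathcal D}$. The set $V_0$ is determined by specifying which of these belong to the set in item 3, and there are $2^{O(R^2m/\sqrt n)}$ ways to do so.

Take the most popular $V_0$ and apply Lemma 7. This gives a thin $V$ containing the required number of members. Let $F$ be the matching of one of them, and put $U'=U(V)\setminus\bigcup_{e\in F}[e]$. The chain meets $U'$ with probability at most
$$\frac{(1+e^{-cn})M-\theta|F|}N+\sum_eq_e=O(Rm/N).$$
Now (4) gives $\Phi(V)\le|F|+w(U')\le M+O(R^3m)$. ∎

*Proof of Proposition 6.* For $\lambda=2m,4m,8m,\dots$, let $\mathcal F_\lambda$ consist of the sets with $R^\beta\lambda/2<\operatorname{def}(I)\le R^\beta\lambda$. It suffices to show that $|\mathcal F_\lambda|\le2^{M-\lambda}$, so suppose not.

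Lemma 10 gives a thin $V_1$ that contains at least $2^{M-2\lambda}$ members and has $\Phi(V_1)\le M+O(R^{\beta+3}\lambda)$. Apply Lemma 8 with $L=n^{(1-\gamma)/4}$ to obtain $V_2$ and $j$. By (5),
$$M-3\lambda-2R^2j\le\Phi(V_2)\le M+O(R^{\beta+3}\lambda)-Lj.$$
So $2R^2j\le\lambda$ for large $n$, and $V_2$ contains at least $2^{M-4\lambda}$ members. Lemma 9 now gives $\Phi(V_2)\le M+O(\lambda)$.

Apply Lemma 8 to $V_2$ with $L=4R^2$, obtaining $V_3$ and $j'$. Then
$$M-5\lambda-2R^2j'\le M+O(\lambda)-4R^2j',$$
so $V_3$ contains at least $2^{M-O(\lambda)}$ members. By Lemma 9 it spans at least $M-R^{O(1)}\lambda$ isolated edges, with an exponent that does not depend on $\beta$. These edges are free for every member contained in $V_3$. For large $\beta$ this contradicts the definition of $\mathcal F_\lambda$. ∎

## 5. Upper bounds for linear k

We say that $f$ has a property *with centre $u$* if it has the property after the variables in $u$ are negated. The following definitions use the centre $0$.

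The *defects* of $f$ are its non-monotone implicants and its zeros of weight greater than $k$. The *support* of such a clause is its set of points of weight $k$. The support of such a zero is its set of $k$-subsets. The union $D_0$ of all supports is exactly the set of $K$ whose standard edge is not free for $I(f)$.

A *row* is the set of all $k$-supersets of a $(k-1)$-set. A *column* is the set of all $k$-subsets of a $(k+1)$-set. The support of a clause with one negative literal is a row with one set missing. Obtain $D(f)$ from $D_0$ by completing these rows, and consider the components of $D(f)$ in the Johnson graph.

Each support is connected, and every member of $D(f)$ has at least $k$ neighbours in $D(f)$. Moreover, at least half of each component lies in $D_0$. Indeed, each added set has $n-k$ members of $D_0$ in its row, while each member of $D_0$ lies in only $k$ rows.

Call a component *large* if it has more than $n^{1.1}$ members, and let $D^+(f)$ be the union of the large components. A *polymer* of $f$ is a non-large component $\Gamma$ that supports a non-monotone implicant. It comes with the list of all defects supported in $\Gamma$, and of all vertices of $I(f)$ on the standard edges indexed by $\Gamma$.

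**Lemma 11.** *Let $W=\sum2^{-|\Gamma|}$, summed over all possible polymers. Then $W\le(1+o(1))\Lambda$.*

*Proof.* A clause with two or more negative literals has support of size $\Omega(n^2)$, and so does a zero of weight at least $k+2$. So a polymer is the union of the rows and columns coming from its defects, and it has at least one row.

Any two rows or columns share at most two sets. Thus any $j\le k/2$ of them, including a row, cover at least $n-k+1+(j-1)k/2$ sets. In particular a polymer has fewer than $k/2$ of them.

Each row of a polymer contains at most one zero, which gives $n-k+2$ possibilities. Members of $\Gamma$ in none of its rows are zeros. So the rows, the columns and these choices determine all zeros supported in $\Gamma$, and these zeros determine the implicants supported there.

Polymers consisting of a single row therefore contribute at most $\Lambda$. By connectivity, at most $\binom n{k-1}n^{O(j)}$ polymers have $j$ rows and columns in total. Those with $j\ge2$ contribute at most $\Lambda\sum_{j\ge2}n^{O(j)}2^{-(j-1)k/2}=o(\Lambda)$. ∎

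**Lemma 12.** *Fix a family $\mathcal D$ of $M\ge0$ $k$-sets, and a set $\mathcal P$ of disjoint polymers of total size $s$. At most $2^{N-M-s}\operatorname{mis}(G_{\mathcal D})$ functions have polymer set $\mathcal P$ and $D^+(f)\subseteq\mathcal D$. If we also require $|D^+(f)|=d$, we need only count the maximal independent sets for which at least $d/2$ standard edges are not free.*

*Proof.* Take such an $f$. For each $K$ in a polymer, choose one endpoint of its standard edge; there are $2^s$ choices. Let $J$ consist of

* the chosen endpoints,
* the vertices of $I(f)$ on all other standard edges,
* the defects supported in $D^+(f)$, and
* the zeros of weight below $k$.

Then $J$ is independent in $G_{\mathcal D}^+$. Extend it to a maximal independent set of that graph. The standard edges indexed by $D_0\cap D^+(f)$ are not free for the extension. Since $\operatorname{mis}(G_{\mathcal D}^+)=2^{N-M}\operatorname{mis}(G_{\mathcal D})$, it suffices to show that sets $J,J'$ coming from different data have an edge between them.

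This is clear if the chosen endpoints differ. Otherwise $f\ne f'$, and we may assume that some zero $z$ of $f$ satisfies an implicant $C$ of $f'$. Since $f$ and $f'$ have the same polymers, neither $z$ nor $C$ is listed in a polymer. Hence $C\in J'$.

If $z\in J$, we are done. If not, $z$ is a defect in a component of $D(f)$ that supports no non-monotone implicant. All $k$-subsets of $z$ are then zeros of $f$ and belong to $J$. One of them satisfies $C$. ∎

**Proposition 13.** *There is $A=A(\varepsilon)$ such that the following hold with $d_{\max}=N2^{-(\log n)^A}$.*

*(a) All but $2^{N-n^{200}}$ functions satisfy $|D(f)|\le d_{\max}$ with some centre.*

*(b) Let $0\le d\le d_{\max}$, and suppose that $n\ge3k$ or $d\ge Ne^{-\varepsilon^2n}$. At most $2^{N-\sqrt d}\,W^j/j!$ functions have exactly $j$ polymers and $|D^+(f)|=d$.*

*Proof.* Take $A=2\beta+2$.

(a) Let $\mathcal D$ consist of all $k$-sets, and take $R=\lceil(\log n)^{A+1}\rceil$. By Proposition 6, all but $2^{N-\xi}\le 2^{N-n^{200}}$ functions have an induced matching $F$ of at least $N-R^\beta\xi$ free edges. Let $F_u$ be the part of $F$ with centre $u$. By Lemma 5 and (1),
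$$\sum_u|F_u|\log(N/|F_u|)=O(nR^\beta\xi).$$
So the largest part has $N-O(nR^\beta\xi)$ edges. With its centre, $|D(f)|\le2|D_0|=O(nR^\beta\xi)\le d_{\max}$.

(b) For $d=0$, apply Lemma 12 with $\mathcal D=\emptyset$ and sum over $\mathcal P$. Otherwise $d>n^{1.1}$. Put
$$R=\lceil(\log n)^2\rceil,\qquad\tau=\frac dn\log\frac Nd\ge cn^{1.1}.$$
Let $X$ be a maximal subset of $D^+(f)$ with pairwise distances at least $3$. Let $\mathcal D$ consist of the sets within distance $2$ of $X$. Then $|X|\le d/k$, $D^+(f)\subseteq\mathcal D$ and $d\le M\le n^4d$. In particular $\mathcal D$ is admissible.

Joining members of $X$ at distance at most $5$ gives a graph with at most $dn^{-1.1}$ components. We can specify $X$ by the set of their roots and a traversal of a spanning forest. So the logarithm of the number of choices for $\mathcal D$ is
$$O\Big(dn^{-1.1}\log\frac Nd+\frac{d\log n}n\Big)=o(\tau/R^\beta),$$
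where we used $\log(N/d)\ge(\log n)^A$.

Now let $I$ be a maximal independent set of $G_{\mathcal D}$ for which at least $d/2$ standard edges are not free. Let $F$ be any induced matching of free edges. The family $\{K:e(0,K)\notin F^+\}$ has between $d/2$ and $n^4d$ members, so (1) gives $\partial F^+\ge c\tau$. Since $\xi\le d/n^2=o(\tau/R^\beta)$, Lemma 5 gives $\operatorname{def}(I)>c'\tau$. By Proposition 6 there are at most $2^{M-c'\tau/R^\beta}$ such $I$.

Apply Lemma 12, and sum over $\mathcal D$ and $\mathcal P$. The claim follows because $c'\tau/(2R^\beta)\ge\sqrt d$: we have $\tau\ge cd$ when $d\le n^3$, and $\tau\ge d/n$ always. ∎

Summing over centres, $j$ and $d$ gives
$$\mathrm{SAT}(k;n)\le(1+o(1))\,2^{N+n}e^W\qquad(\varepsilon n\le k\le n/3).\tag{6}$$

Now let $n/3<k\le(1/2-\varepsilon)n$, and put $d_0=\lceil Ne^{-\varepsilon^2n}\rceil$. Proposition 13(b) handles $d_0\le d\le d_{\max}$. If $d<d_0$, choose $\mathcal D\supseteq D^+(f)$ of size $d_0$, in at most $2^{nd_0}$ ways.

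A maximal independent set of $G_{\mathcal D}$ is determined by a minimal subset of its clauses having the same neighbourhood. These clauses, with private neighbours, form an induced matching, so there are at most $2d_0$ of them. Hence $\operatorname{mis}(G_{\mathcal D})\le2^{O(nd_0)}$. Lemmas 11 and 12 now give
$$\log\mathrm{SAT}(k;n)\le N+O(nd_0+\Lambda)=(1+O(e^{-cn}))N.\tag{7}$$

## 6. From linear k to smaller k

In this section $k\ge k_0$ and $n\ge\kappa k$. Here $\kappa$ is a sufficiently large absolute integer, and $k_0$ is sufficiently large in terms of $\kappa$.

Let $b(f)$ be the number of non-monotone implicants of $f$. Let $r(f)$ be the number of points of weight $k-1$ at which $f=1$. Then
$$b(f)\le n^2r(f)^3.\tag{8}$$
Indeed, an implicant with $i\ge1$ negative literals has $\binom{n-k}{i-1}\le r(f)$ points of weight $k-1$. Given $i$ and one such point, there are $\binom{k-1}{i-1}\le r(f)$ choices for the positive variables, and $\binom{n-k+1}i\le n\,r(f)$ choices for the negative ones.

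We need an elementary expansion estimate of Kruskal–Katona type.

**Lemma 14.** *Let $\mathcal X$ be a family of $(t+1)$-sets and $\mathcal Y$ a family of $t$-sets, with $|\mathcal X|+|\mathcal Y|<\binom{a+b}a$. There are at most $a|\mathcal X|+b|\mathcal Y|$ containments between them.*

*Proof.* Otherwise, repeatedly deleting vertices of small degree leaves a nonempty containment graph in which upper vertices have degree at least $a$ and lower vertices have degree at least $b$. We show by induction that any such graph has at least $\binom{a+b}a$ vertices. This is clear if $ab=0$. Otherwise take an edge $Y\subset Y+y$. The vertices containing $y$ form such a graph with parameters $(a-1,b)$, and the other vertices form one with parameters $(a,b-1)$. Add the two bounds. ∎

Put
$$j=\lfloor(n/k)^{1/10}\rfloor,\qquad X=\binom{\lfloor k/8\rfloor+j}{j},\qquad m_0=X/n^8.$$
Both $\lfloor k/8\rfloor$ and $j$ exceed $10^5$, and the larger exceeds $n^{1/12}$. If $n\ge k^{30}$, then $j/k\ge n^{1/20}$, and so $X\ge n^{k/200}$. Hence
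$$m_0\ge n^{900},\qquad\text{and}\qquad m_0\ge2^kn^{900}\ \text{ if }n\ge k^{30}.\tag{9}$$

**Lemma 15.** *For $1\le r\le m_0/n$, at most $2^{N+2-r\sqrt n}$ functions satisfy $b(f)\le m_0$ and $r(f)\ge r$.*

*Proof.* Represent $f$ by a minimal formula $\mathcal N\cup\mathcal H$, where $\mathcal N$ is the non-monotone part. We view the monotone part $\mathcal H$ as a family of $k$-sets. There are at most $4^{nm_0}$ choices for $\mathcal N$. Put $r_0=\lfloor X/n^3\rfloor$.

*Claim.* Let $\ell\in\{k,\min(j,k)\}$ and $1\le t\le r_0$. Suppose that $\mathcal N$ covers at least $t$ points of weight $k-1$, and that each of its clauses has at most $\ell$ negative literals. Then there are at most $2^{N-tn/(50j^2\ell^2)}$ choices for $\mathcal H$.

To prove this, fix $t$ such points. Let $\mathcal B$ be the family of their $k$-supersets that are covered by $\mathcal N$. Each point has at least $n/2$ of these. Lemma 14 with $(a,b)=(j,\lfloor n/4\rfloor)$ gives $|\mathcal B|\ge tn/(4j)$.

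For $K\in\mathcal B$, let $Q_K$ be the set of negative variables of a clause of $\mathcal N$ covering $K$. Put $s=\lceil\log\ell\rceil+1$. A *test* for $K$ consists of $K$ together with $s$ sets of the form $K-a+y$ for each $y\in Q_K$. It has at most $\ell^2$ members.

Suppose $\mathcal H$ contains $K$ and, for each $y\in Q_K$, one of the $s$ sets. Then the monotone clause $K$ is redundant, because a point above $K$ either avoids $Q_K$ or contains one of these sets. A uniformly random $\mathcal H$ fails a given test in this way with probability at least $1/4$.

Take a maximal family of disjoint tests, with union $\mathcal W$. For each $K\in\mathcal B\setminus\mathcal W$, maximality gives a set $K+y$ with at least $k/2$ subsets in $\mathcal W$. Choose one for each $K$, and let $\mathcal X$ be the resulting family. If $|\mathcal W|\le|\mathcal B|$, Lemma 14 with $(a,b)=(\lfloor k/8\rfloor,j)$ gives $|\mathcal X|\le3j|\mathcal W|/k$. Then
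$$|\mathcal B|\le|\mathcal W|+(k+1)|\mathcal X|\le5j|\mathcal W|.$$
So in every case there are at least $tn/(20j^2\ell^2)$ disjoint tests. They are independent, and the claim follows.

We now distinguish three cases.

*Case 1: $r(f)\ge r_0$.* The claim with $t=r_0$ and $\ell=k$, together with $jk\le n$, bounds the number of functions by $4^{nm_0}2^{N-r_0/(50n)}\le2^{N-m_0}$.

*Case 2: some clause of $\mathcal N$ has a private point of weight at least $k+j$.* Then some $(k+j)$-set contains no member of $\mathcal H$. There are at most $4^{nm_0}2^n2^{N-X}\le2^{N-m_0}$ such functions.

*Case 3: neither holds.* Write $t=r(f)$. A clause with $i$ negative literals has $\binom{n-k}{i-1}\le t<X$, so $i\le j$.

Let $t_i$ be the number of ones of $f$ of weight $k-i$. For $i\ge1$, each of these has at least $n/2$ ones immediately above it. So $t_{i+1}\le t_i$, and Lemma 14 improves this to $t_{i+1}\le(4j/n)t_i$.

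Consider the clauses of $\mathcal N$ with a given set $P$ of $k-i$ positive variables. To each, associate the pair $(Q,z\setminus P)$, where $Q$ is its set of negative variables and $z$ is a private point. By Bollobás's inequality there are at most $\binom{2i+j}i\le(3j)^i$ such clauses. Therefore
$$|\mathcal N|\le\sum_{i\ge1}t(4j/n)^{i-1}(3j)^i\le6jt.$$
There are at most $(2en/k)^k$ clauses in all, so $\mathcal N$ can be chosen in $2^{O(tnj^{-9}\log j)}$ ways. By the claim, $\mathcal H$ can then be chosen in at most $2^{N-tn/(50j^4)}$ ways. The product is at most $2^{N-tn/j^5}\le2^{N-t\sqrt n}$.

Sum over $t\ge r$ and add the first two cases. ∎

**Proposition 16.** *For $k\ge k_0$ and $n\ge\kappa k$, at most $2^{N+n+3-\sqrt n}$ $k$-SAT functions are not unate.*

*Proof.* Fix $k$ and put $n_1=k^{30}$. Define $g(n)=n^3$ for $n\ge n_1$, and $g(n)=n_1^3+3n_1(n_1-n)$ for $n<n_1$. Then $n^3\le g(n)\le n^{100}$.

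Call $f$ *good* if $b(f)\le n^{700}$ with some centre. We prove by induction on $n$ that
$$\text{at most }2^{N-g(n)}\text{ functions are not good.}\tag{10}$$
By (8) and Lemma 15 with $r=1$, statement (10) implies the proposition for the same $n$. In particular it implies $\mathrm{SAT}(k;n)\le2^{N+n+1}$.

*Base case: $n=\kappa k$.* Apply Proposition 13 with $\varepsilon=1/\kappa$, noting that $W\le1$ here. All but $2^{N-n^{100}}$ functions have a centre with $|D^+(f)|\le n^{210}$ and at most $n^{110}$ polymers. Their non-monotone implicants then cover at most $2n^{210}$ points of weight $k$. Each one of $f$ of weight $k-1$ lies below at least $k$ of these points, so $r(f)\le2n^{210}$. By (8), $f$ is good.

*Inductive step.* Call a function of $n$ variables *fine* if it is good and, for all distinct variables $y,y'$, more than $2n^{700}$ of its implicants use $y$ and omit $y'$. The number of good functions that are not fine is at most
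$$2^{N-\binom{n-2}{k-1}+O(n^{701})}\le2^{N-g(n)}.$$
So at most $2^{N-g(n)+1}$ functions are not fine.

Now consider $n+1$ variables, and write $N'$ and $m_0'$ for the corresponding parameters. By (8) and Lemma 15 with $r=(n+1)^{200}$, at most $2^{N'-g(n+1)-1}$ functions that are not good satisfy $b(f)\le m_0'$ with some centre. Let $\mathcal F$ be the family of functions with no such centre. Suppose, for a contradiction, that $|\mathcal F|>2^{N'-g(n+1)-1}$.

Choose $f\in\mathcal F$ uniformly. Let $f_y$ be the disjunction of the implicants of $f$ that omit the variable $y$. These are exactly the implicants of $f_y$, viewed as a function of $n$ variables. By Shearer's inequality,
$$\sum_yH(f_y)\ge(n+1-k)H(f)\ge(n+1)N-(n+1-k)(g(n+1)+1).$$
If $p_y$ is the probability that $f_y$ is not fine, then $H(f_y)\le N+n+2-p_y\,g(n)$. Hence
$$\sum_yp_y\le\frac{(n+1)(n+2)+(n+1-k)(g(n+1)+1)}{g(n)}.$$
The right side is less than $n+1-k$ if $n<n_1$, and less than $n+5-k$ if $n\ge n_1$. So some $f\in\mathcal F$ has $k+1$ fine restrictions $f_y$ in the first case, and $k-4$ in the second.

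Choose a centre witnessing goodness for each of these restrictions. Any two centres agree on their common variables. Indeed, suppose those of $f_y$ and $f_{y'}$ differ at $i$. Then each implicant using $i$ and omitting $y,y'$ is non-monotone for one of the two centres. There are more than $2n^{700}$ such implicants, which is impossible.

The centres therefore combine into a single centre for $f$. No clause uses $k+1$ given variables, and at most $2^k(n+1)^4$ clauses use $k-4$ given variables. With this centre, $b(f)\le(k+1)n^{700}$ in the first case and $b(f)\le kn^{700}+2^k(n+1)^4$ in the second. By (9), $b(f)\le m_0'$, contradicting $f\in\mathcal F$. ∎

## 7. Lower bounds and proofs of the theorems

Given a family $\mathcal H$ of $k$-sets, call a $(k-1)$-set $P$ *available* if $\mathcal H$ contains every $k$-superset of $P$, except possibly one set $P+y$. Adding the clause $\bar x_y\wedge\bigwedge_{i\in P}x_i$ to the monotone formula $\mathcal H$ then changes the function only at $P$. So the pairs $(\mathcal H,\mathcal A)$, where $\mathcal A$ is a family of available sets, give distinct $k$-SAT functions.

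For uniform $\mathcal H$, the availability of $P$ is an increasing event of probability $p=(n-k+2)2^{-(n-k+1)}$. Increasing events are positively correlated (Harris [9]). Hence each $\mathcal A$ occurs in at least $2^Np^{|\mathcal A|}$ pairs, and
$$\mathrm{SAT}(k;n)\ge2^N(1+p)^{\binom n{k-1}}\ge2^N\max\big(2^\Lambda,\ e^{(1-p)\Lambda}\big).\tag{11}$$

**Proof of Theorem 1.** The upper bound follows from three results. For $k<k_0$ it is the theorem of [2]. For $k_0\le k\le n/\kappa$ it follows from Proposition 16. For $n/\kappa\le k\le n/3$ it follows from (6) and Lemma 11.

For the lower bound, if $k\le n/5$ then $\Lambda=o(1)$, and the unate functions suffice. If $\Lambda\ge n^2$, then (11) suffices.

In the remaining case, keep only the pairs with $|\mathcal A|\le n^3$. By Markov's inequality applied to the weights $p^{|\mathcal A|}$, there are still at least $(1-o(1))2^Ne^{(1-p)\Lambda}$ pairs. Discard those in which some variable lies in at most $2n^3$ members of $\mathcal H$. These number at most $2^{N-\binom{n-1}{k-1}+O(n^4)}=o(2^N)$.

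In every coordinate direction, each remaining function decreases along at most $n^3$ edges of the cube and increases along more than $n^3$. So the $2^n$ negations of this family are pairwise disjoint, which gives the lower bound. ∎

**Proof of Theorem 2.** For $k\le n/3$, Theorem 1 shows that the proportion is
$$\exp(-(1+o(1))\Lambda+o(1))=e^{-\Lambda}+o(1).$$

For $n/3<k\le n-1$, write $\Lambda=\binom ns(s+1)2^{-s}$ with $s=n-k+1$. This is log-concave in $s$, and checking the two ends of the range gives $\Lambda=\Omega(n^2)$. By (11), the proportion is at most $2^{n-\Lambda}=o(1)$.

For $k=n$ we have $\Lambda=n$, and at most $2^{n+1}$ of the $2^{2^n}$ functions are unate. ∎

**Proof of Theorem 3.** We may assume $\varepsilon\le1/6$. For $k\le n/3$, use Theorem 1 and $\Lambda=O(e^{-cn}N)$. For larger $k$, use (7) and $\mathrm{SAT}(k;n)\ge2^N$; here the term $n$ is absorbed in the error. ∎

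## References

1. P. Allen, Almost every 2-SAT function is unate, *Israel J. Math.* 161 (2007).
2. J. Balogh, D. Dong, B. Lidický, N. Mani, Y. Zhao, Nearly all $k$-SAT functions are unate, *J. Eur. Math. Soc.* (2026), doi:10.4171/JEMS/1791.
3. B. Bollobás, On generalized graphs, *Acta Math. Acad. Sci. Hungar.* 16 (1965).
4. B. Bollobás, G. Brightwell, The number of $k$-SAT functions, *Random Structures Algorithms* 22 (2003), 227–247.
5. B. Bollobás, G. Brightwell, I. Leader, The number of 2-SAT functions, *Israel J. Math.* 133 (2003), 45–60.
6. F. Chung, R. Graham, P. Frankl, J. Shearer, Some intersection theorems for ordered sets and graphs, *J. Combin. Theory Ser. A* 43 (1986).
7. D. Ellis, Irredundant families of subcubes, arXiv:1003.2960.
8. Y. Filmus, R. O'Donnell, X. Wu, A log-Sobolev inequality for the multislice, with applications, arXiv:1809.03546.
9. T. Harris, A lower bound for the critical probability in a certain percolation process, *Proc. Cambridge Philos. Soc.* 56 (1960).
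10. L. Ilinca, J. Kahn, The number of 3-SAT functions, *Israel J. Math.* 192 (2012); arXiv:1005.2861.
11. D. Kleitman, K. Winston, On the number of graphs without 4-cycles, *Discrete Math.* 41 (1982).
12. T.-Y. Lee, H.-T. Yau, Logarithmic Sobolev inequality for some models of random walks, *Ann. Probab.* 26 (1998).
13. R. Meshulam, On families of faces in discrete cubes, *Graphs Combin.* 8 (1992).
14. D. Galvin, Independent sets in the discrete hypercube, arXiv:1901.01991.
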